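\documentclass[a4paper,12pt]{amsart}
\usepackage[centering,total={14.5cm,24cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{con}[prop]{Construction}
\newtheorem{expl}[prop]{Example}
\newtheorem*{defiintro}{Definition}
\theoremstyle{remark}
\newtheorem*{remintro}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ct}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Invariant distributions on character varieties]{Dehn twists, roots of unity and invariant distributions on $\SU(2)$ character varieties}
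\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goldman proved that mapping class groups act ergodically on $\SU(2)$ character varieties. We show that in positive genus the symplectic volume is essentially the only invariant \emph{distribution}. On the smooth character varieties of the one-holed torus every invariant distribution, of any order, is a combination of the area and of counting measures on finite orbits. For larger surfaces of positive genus every invariant distribution is a multiple of the volume near each point with dense orbit. The same holds for the action of $\Aut(F_n)$ on $\SU(2)^n$, $n\geq3$. The proof compares a distribution with its Galois conjugates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The mapping class group of a surface acts on the moduli space of flat $\SU(2)$-connections and preserves its symplectic volume. This action is ergodic by a theorem of Goldman \cite{Gol97}, which was extended to all compact groups in \cite{PiX}. Dense orbits were studied in \cite{PX1}, \cite{PX2} and \cite{GT}. For the one-holed torus and the four-holed sphere the invariant probability measures, and even the stationary ones, were classified by Cantat, Dupont and Martin-Baillon \cite{CDM}.

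We consider the next problem in this series, which is to determine the invariant distributions. They are the obstructions to solving the cohomological equation in smooth functions, and they can be abundant even when there is only one invariant measure, as for horocycle flows \cite{FF}. The arguments for measures do not apply to them. A Dehn twist rotates the level sets of a trace function, and a measure can be split into a part on the rational levels and a part on the irrational ones. A distribution cannot be split in this way, because the rational levels are dense. We know of no earlier classification that covers distributions of arbitrary order.

\begin{defiintro}
Let $\Sigma$ be a compact connected oriented surface of genus $g\geq1$, with a conjugacy class of $\SU(2)$ attached to each boundary component. Let $M$ be the manifold of conjugacy classes of irreducible representations $\pi_1(\Sigma)\to\SU(2)$ with these boundary holonomies, and let $\vol$ be its symplectic volume. Let $\Gamma$ be the mapping class group of $\Sigma$, fixing the boundary. An \emph{invariant distribution} is a continuous linear map $\mu:C_c^\infty(M)\to\C$ with $\mu(f\circ\gamma)=\mu(f)$ for all $\gamma\in\Gamma$.
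\end{defiintro}

For the one-holed torus with boundary trace $\kappa-2$, where $0<\kappa<4$, the manifold $M$ is the $2$-sphere
\[ S_\kappa=\{(x,y,z)\in[-2,2]^3 \mid x^2+y^2+z^2-xyz=\kappa\}. \]

\begin{thmintro}
\label{thm:torus}
Let $0<\kappa<4$. The invariant distributions on $S_\kappa$ form a finite-dimensional space, spanned by the area measure and the counting measures of the finite orbits. Its dimension is $2$ unless $\kappa\in\{2,3,(5\pm\sqrt5)/2\}$.
\end{thmintro}

The proof is arithmetic. A Dehn twist rotates the conic $x=\zeta+\zeta^{-1}$ by $\zeta$, and for $\zeta$ close to $1$ this conic misses $S_\kappa$. Each root of unity close to $1$ therefore gives linear relations among the moments of an invariant distribution. A bounded number of $w$-th roots of unity, for each large $w$, suffices to determine all moments from finitely many (Proposition \ref{prop:step}). By Dirichlet's approximation theorem enough of these relations are shared by the moments and any one of their Galois conjugates. This forces all moments into one finitely generated field, and then the relations hold for all but finitely many roots of unity (Theorem \ref{thm:galois}). So only finitely many rational levels matter, and away from them the distribution is invariant under the twist flow.

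We carry out this argument for sections of line bundles on $S_\kappa$, which allows us to apply it to a handle of any surface.

\begin{thmintro}
\label{thm:surface}
Suppose that $g\geq2$, or that $g=1$ and at least two boundary classes are not central. For every invariant distribution $\mu$ on $M$ there is a $c\in\C$ such that $\mu-c\cdot\vol$ has nowhere dense support. In particular $\mu=c\cdot\vol$ near every point with dense orbit. If $\Sigma$ is closed, then $\mu=c\cdot\vol$ near every representation with dense image in $\SU(2)$.
\end{thmintro}

\begin{thmintro}
\label{thm:free}
Let $n\geq3$. Every $\Aut(F_n)$-invariant distribution on $\SU(2)^n$ is the sum of a multiple of Haar measure and a distribution with nowhere dense support.
\end{thmintro}

\begin{remintro}
If $g=1$ and at most one boundary class is not central, then $M$ is some $S_\kappa$, a point or empty. So Theorems \ref{thm:torus} and \ref{thm:surface} cover all surfaces of positive genus. We do not treat genus zero. By the Hahn--Banach theorem, Theorem \ref{thm:torus} says that a smooth function on $S_\kappa$ is a $C^\infty$-limit of finite sums of coboundaries $f\circ\gamma-f$ if and only if its integral and its sums over the finite orbits vanish.
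\end{remintro}

\begin{remintro}
The idea of reducing polynomials modulo coboundaries, and of obtaining relations from rotation numbers that do not occur, comes from Martin's work on Markoff surfaces over finite fields \cite{Mar}. Fourier expansions of trace functions along twist flows, and their leading coefficients, were used by Charles and March\'e \cite{CM}. The passage from Dehn twists to twist flows is Goldman's \cite{Gol97}, \cite{GX}. The main new step is the Galois argument of \S\ref{S:galois}.
\end{remintro}

\section{The one-holed torus}
\label{S:torus}

Write $G=\SU(2)$. The two standard Dehn twists of the one-holed torus act on $G^2$ by
\[ t_1(A,B)=(A,BA),\qquad t_2(A,B)=(AB,B). \]
They preserve Haar measure and the commutator $[A,B]=ABA^{-1}B^{-1}$. Let $\Lambda$ be the group they generate. Put $x=\tr A$, $y=\tr B$, $z=\tr AB$, so that $\tr[A,B]=x^2+y^2+z^2-xyz-2$. These functions identify $S_\kappa$ with the space of conjugacy classes of pairs with $\tr[A,B]=\kappa-2$, and $\Lambda$ induces the mapping class group action, see \cite{Gol97}.

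Fix $0<\kappa<4$. The sphere $S_\kappa$ is Zariski dense in an irreducible cubic surface, so its ring of polynomial functions is
\[ R=\C[x,y,z]/(x^2+y^2+z^2-xyz-\kappa). \]
The automorphisms $\tau=t_1^\star$, $\tau'=t_2^\star$ and $\rho=\tau'\tau^{-1}$ of $R$ are
\begin{align*}
\tau &: (x,y,z)\mapsto(x,z,xz-y),\\
\tau' &: (x,y,z)\mapsto(z,y,yz-x),\\
\rho &: (x,y,z)\mapsto(z,x,y).
\end{align*}
On $S_\kappa$ we have $|x|\leq\sqrt\kappa<2$. For $|a|<\sqrt\kappa$ the level set $x=a$ is an ellipse, on which $t_1$ is conjugate to the rotation by $\arccos(a/2)$.

\begin{lem}
\label{lem:algebraic}
A $\Lambda$-invariant real algebraic subset $Z\subsetneq S_\kappa$ is finite.
\end{lem}

\begin{proof}
If the semialgebraic set $x(Z)$ is infinite, it contains an interval. Then $Z$ contains all ellipses over this interval with irrational rotation number, so it has interior points, which is impossible. Hence $x(Z)$ is finite. Using $\rho$, so are $y(Z)$ and $z(Z)$.
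\end{proof}

\begin{prop}[\cite{PX1}, see also \cite{DM}]
\label{prop:orbits}
If $\kappa$ does not lie in the set $\mathcal{K}=\{2,3,(5\pm\sqrt5)/2\}$, then the only finite $\Lambda$-orbit on $S_\kappa$ consists of the six points on the coordinate axes.
\end{prop}

The values in $\mathcal K$ come from generating pairs of the binary polyhedral groups.

\begin{con}[Fourier expansion]
Let $\xi$ and $U$ be variables and put
\[ x=\xi+\xi^{-1},\qquad y=U+\beta U^{-1},\qquad z=\xi U+\beta\xi^{-1}U^{-1},\qquad\beta=\frac{x^2-\kappa}{x^2-4}. \]
This defines a homomorphism $R\to\C(\xi)[U^{\pm1}]$, under which $\tau$ becomes $U\mapsto\xi U$. Write $[f]_j$ for the coefficient of $U^j$ in $f$ and $\ct f=[f]_0$. Let $R_w$ be the set of $f\in R$ with $[f]_j=0$ for $|j|>w$. The degree of a rational function of $\xi$ is its pole order at $\xi=\infty$, and $\deg0=-\infty$. On $\C(x)$ this agrees with the degree in $x$.
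\end{con}

\begin{lem}
\label{lem:fourier}
\ 
\begin{enumerate}
\item We have $R_0=\C[x]$. For $w\geq1$ the map $f\mapsto[f]_w$ induces an isomorphism $R_w/R_{w-1}\to\C[\xi^{\pm1}]$.
\item We have $\ct f\in\C(x)$ and $\ct{\tau f}=\ct f$ for all $f\in R$.
\item For each $s\in R$ there is an integer $c$ such that $s\in R_c$ and, for all $i,j\geq0$,
\[ \deg\ct{sy^ix^j}\leq j+c,\qquad \deg\ct{sy^iz^j}\leq\tfrac12(i+j)+c. \]
\end{enumerate}
\end{lem}

\begin{proof}
The ring $R$ is free over $\C[x]$, with basis consisting of $1$ and the elements $y^w,y^{w-1}z\in R_w$ for $w\geq1$. Their coefficients of $U^w$ are $1$ and $\xi$, which form a basis of $\C[\xi^{\pm1}]$ over $\C[x]$. This gives (1). The involution $(\xi,U)\mapsto(\xi^{-1},\beta U^{-1})$ fixes $x,y,z$, which gives (2). Since $\deg\beta=0$, all coefficients of $y^i$ have degree at most $0$. In terms of the variable $\xi^{1/2}U$, all coefficients of $y$ and $z$ have degree at most $1/2$. As $s$ has finitely many coefficients, (3) follows.
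\end{proof}

\section{Invariant functionals}
\label{S:functionals}

Polynomial sections of an equivariant line bundle will appear in the following form.

\begin{defi}
A \emph{twisted ideal} is an ideal $L\subset R$ that satisfies $\tau L=L$ and contains a nonzero polynomial $q\in\C[x]$, together with a $\C$-linear bijection $\tau'_L:L\to L$ such that
\[ \tau'_L(rf)=\tau'(r)\tau'_L(f)\qquad(r\in R,\ f\in L). \]
Put $\rho_L=\tau'_L\tau^{-1}$. A linear map $\ell:L\to\C$ is \emph{invariant} if $\ell\circ\tau=\ell\circ\tau'_L=\ell$.
\end{defi}

The basic example is $L=R$ with $\tau_L'=\tau'$. We fix a twisted ideal $L$ and a polynomial $q$ as above. Since $\tau x=x$, the quotient $\overline L=L/(\tau-1)L$ is a $\C[x]$-module, and invariant functionals factor through it.

\begin{defi}
An invariant functional is \emph{regular at} $\zeta\in\C^\times$ if it vanishes on all elements of $\overline L$ that are killed by a power of $x-\zeta-\zeta^{-1}$.
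\end{defi}

\begin{lem}
\label{lem:torsion}
If $f\in L\cap R_w$ and $\ct f=0$, then the class of $f$ in $\overline L$ is killed by $\prod_{j=1}^w(2-\xi^j-\xi^{-j})\in\C[x]$. All roots of this polynomial have the form $\zeta+\zeta^{-1}$ with $\zeta$ a root of unity.
\end{lem}

\begin{proof}
The operator $\prod_{j=1}^w(\tau^2-(\xi^j+\xi^{-j})\tau+1)\in\C[x][\tau]$ kills $U^{\pm1},\ldots,U^{\pm w}$, hence $f$. Now set $\tau=1$.
\end{proof}

\begin{defi}
Put $L_w=L\cap R_w$ and
\[ E_w=\{f\in L_w\mid\deg\ct f\leq 2w/3\}. \]
These vector spaces form an increasing sequence with union $L$, and $(\tau-1)L_w\subset E_w$.
\end{defi}

\begin{lem}
\label{lem:finite}
The image of $E_w$ in $\overline L$ is finite-dimensional.
\end{lem}

\begin{proof}
For $j\geq1$ the quotient $L_j/L_{j-1}$ is isomorphic to $I_j=[L_j]_j\subset\C[\xi^{\pm1}]$, a finitely generated $\C[x]$-module. The map $\tau-1$ acts on it by multiplication with $\xi^j-1$. This is injective and $\C[x]$-linear, so its cokernel is finite-dimensional. Hence $(\tau-1)L_w+L_0$ has finite codimension in $L_w$. Its intersection with $E_w$ is $(\tau-1)L_w+(L_0\cap E_w)$, and $L_0\cap E_w$ consists of polynomials in $x$ of bounded degree.
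\end{proof}

\begin{lem}
\label{lem:relation}
Let $\zeta^w=1$, $\zeta\neq\pm1$ and $a=\zeta+\zeta^{-1}$. There is an element $Q_\zeta\in R_w$ with $(x-a)Q_\zeta\in(\tau-1)R$ such that $[Q_\zeta]_w$ is nonzero at $\xi=\zeta$ and vanishes at all other $w$-th roots of unity.
\end{lem}

\begin{proof}
Put $P=z-\zeta^{-1}y$. Then $\tau P=\zeta P+(x-a)z$, so $(\tau-1)P^w=(x-a)Q_\zeta$ for some $Q_\zeta\in R_w$. Since $x-a=\xi^{-1}(\xi-\zeta)(\xi-\zeta^{-1})$, we get
\[ [Q_\zeta]_w=\xi\,(\xi-\zeta^{-1})^{w-1}\,\frac{\xi^w-1}{\xi-\zeta}.\qedhere \]
\end{proof}

\begin{prop}
\label{prop:step}
There are integers $r$ and $w_1$, depending only on the twisted ideal, such that the following holds for all $w>w_1$. If an invariant functional $\ell$ vanishes on $E_{w-1}$ and is regular at $r$ distinct $w$-th roots of unity, then it vanishes on $E_w$.
\end{prop}

\begin{proof}
Multiplication with $y$ and $z$ shows that $I_j+\xi I_j\subset I_{j+1}$, and $q\in I_j$ because $qy^j\in L_j$. The $\C[x]$-module $\C[\xi^{\pm1}]$ is Noetherian. So there is a $w_0\geq1$ such that all $I_j$ with $j\geq w_0$ are equal to one ideal $(p)\subset\C[\xi^{\pm1}]$, and $p$ divides $q$. Choose $s\in L_{w_0}$ with $[s]_{w_0}=p$. Choose $c\geq\deg q$ such that Lemma \ref{lem:fourier}(3) holds for the four elements $s$, $(\tau'_L)^{-1}s$, $\rho_Ls$ and $\rho_L^{-1}q$. Put
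\[ r_0=w_0+2c+1,\qquad r=r_0+2+2\deg q, \]
and choose $w_1\geq r_0$ such that for all $w>w_1$
\[ \tfrac12w+c\leq\tfrac23(w-1),\qquad \tfrac23w+c\leq w-1. \]

We first show that $\ell$ vanishes on $E_w\cap L_{w-1}$. For $0\leq e\leq2w/3$ we have $\rho_L^{-1}(x^eq)=y^e\rho_L^{-1}(q)\in E_{w-1}$, so $\ell(x^eq)=0$. Given $f\in E_w\cap L_{w-1}$, let $\varphi\in\C[x]$ be the polynomial part of $\ct f/q$. It has degree at most $2w/3$, so $\ell(\varphi q)=0$. Moreover $\deg\ct{f-\varphi q}<c$, so $f-\varphi q\in E_{w-1}$. Hence $\ell(f)=0$.

It now suffices to show that the vector space
\[ V=\{[f]_w/p\mid f\in E_w,\ \ell(f)=0\} \]
is all of $\C[\xi^{\pm1}]$. Indeed, every element of $E_w$ is then the sum of an element of $\ker\ell$ and an element of $E_w\cap L_{w-1}$. We exhibit three kinds of elements of $V$.

(i) Taking $f\in(\tau-1)L_w$ shows that $V$ contains the ideal $(\xi^w-1)$.

(ii) Let $i+j=w-w_0$ with $i,j>c$, and $f=sy^iz^j$. Then $f\in E_w$ and $[f]_w=p\xi^j$. We have
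\[ (\tau_L')^{-1}f=(\tau_L')^{-1}(s)\,y^ix^j,\qquad \rho_Lf=\rho_L(s)\,y^jx^i. \]
Both lie in $L_{w-1}$, because $i+c$ and $j+c$ are less than $w$. The constant term of one of them has degree at most $\min(i,j)+c\leq w/2+c$. This one lies in $E_{w-1}$, so $\ell(f)=0$. Hence $\xi^j\in V$ for $c<j<w-w_0-c$.

(iii) Among the given roots of unity there are $r_0$ roots $\zeta\neq\pm1$ with $q(\zeta+\zeta^{-1})\neq0$. For each of them put $f=qQ_\zeta$. Then $(x-\zeta-\zeta^{-1})f\in(\tau-1)L$, so $\ct f=0$ and $\ell(f)=0$. In particular $f\in E_w$. On the $w$-th roots of unity, $[f]_w/p=(q/p)[Q_\zeta]_w$ is nonzero exactly at $\zeta$. Together with (i) this gives $\sum_{j=0}^{w-1}\zeta^{-j}\xi^j\in V$.

The quotient of $\C[\xi^{\pm1}]$ by the elements (i) and (ii) has as a basis the $r_0$ consecutive powers $\xi^j$ with $-w_0-c\leq j\leq c$. In this basis the elements (iii) form the Vandermonde matrix $(\zeta^{-j})$, which is invertible.
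\end{proof}

\section{Galois conjugation}
\label{S:galois}

For $0<\varepsilon<1$ call an invariant functional \emph{$\varepsilon$-regular} if it is regular at all roots of unity $\zeta$ with $|\arg\zeta|<\varepsilon$. For large $w$ there are more than $r$ such $w$-th roots. So Proposition \ref{prop:step} and Lemma \ref{lem:finite} give the following.

\begin{cor}
\label{cor:finite}
The $\varepsilon$-regular functionals on $L$ form a finite-dimensional space.
\end{cor}

\begin{thm}
\label{thm:galois}
An $\varepsilon$-regular functional is regular at all but finitely many roots of unity.
\end{thm}

\begin{proof}
Choose generators $g_1,\ldots,g_m$ of the ideal $L$. Let $F_0\subset\C$ be the field generated by $\kappa$ and the coefficients of the $g_i$ and $\tau'_L(g_i)$. An automorphism $\sigma\in\Aut(\C/F_0)$ acts on $R$ through the coefficients. It preserves $L$ and commutes with $\tau$ and $\tau'_L$. So if $\ell$ is invariant, then so is
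\[ \ell^\sigma=\sigma\circ\ell\circ\sigma^{-1}, \]
and if $\ell$ is regular at $\zeta$, then $\ell^\sigma$ is regular at $\sigma\zeta$.

Let $\ell$ be $\varepsilon$-regular. Choose $w_2\geq w_1$ with $2\pi r/\sqrt{w_2}<\varepsilon$. The elements of $L$ with coefficients in $F_0$ span $L$. By Lemma \ref{lem:finite} there are finitely many of them, say $f_1,\ldots,f_d$, whose span in $\overline L$ contains the image of $E_{w_2}$. Put $F=F_0(\ell(f_1),\ldots,\ell(f_d))$.

\underline{Claim}: $\ell^\sigma=\ell$ for all $\sigma\in\Aut(\C/F)$.

By construction $\ell^\sigma-\ell$ vanishes on $E_{w_2}$. Let $w>w_2$, and let $\sigma^{-1}$ act on the $w$-th roots of unity as the $u$-th power. By Dirichlet's approximation theorem there is an integer $1\leq j\leq\sqrt w$ such that $uj/w$ is within $1/\sqrt w$ of an integer. Consider
\[ \zeta_\nu=\exp(2\pi i\nu j/w),\qquad\nu=1,\ldots,r. \]
These are distinct, and both $\zeta_\nu$ and $\sigma^{-1}\zeta_\nu$ have argument of absolute value at most $2\pi r/\sqrt w<\varepsilon$. So $\ell$ and $\ell^\sigma$ are both regular at every $\zeta_\nu$, and so is their difference. By Proposition \ref{prop:step} and induction, $\ell^\sigma-\ell$ vanishes on every $E_w$. This proves the claim.

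It follows that the set of roots of unity at which $\ell$ is regular is stable under $\Aut(\C/F)$. It remains to show that every root of unity of large order $w$ is conjugate over $F$ to one of argument less than $\varepsilon$. The field $F$ is finitely generated, so its intersection with the maximal cyclotomic extension of $\Q$ lies in $\Q(e^{2\pi i/N})$ for some $N$. Write the given root as $e^{2\pi ij/w}$ with $j$ prime to $wN$. The number $w$ has at most $\log_2w$ prime factors. By the prime number theorem for progressions modulo $N$, for large $w$ there is a prime $p<\varepsilon w/2\pi$ with $p\equiv j\pmod N$ and $p\nmid w$. The unit $j/p$ modulo $wN$ defines an automorphism of $\Q(e^{2\pi i/(wN)})$ that fixes $\Q(e^{2\pi i/N})$. It therefore extends to an element of $\Aut(\C/F)$, and it maps $e^{2\pi ip/w}$ to $e^{2\pi ij/w}$.
\end{proof}

\section{Invariant distributions}
\label{S:distributions}

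Write $\kappa=2+2\cos\theta$ with $0<\theta<\pi$, and put $\lambda=e^{i\theta}$. Let $T\subset G$ be the diagonal torus and
\[ K_\theta=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad Y_\theta=\{(A,B)\in G^2\mid[A,B]=K_\theta\}. \]
The commutator map is a submersion at noncommuting pairs. So $Y_\theta$ is a compact $3$-manifold, and Haar measure induces a smooth volume on it. The group $\Lambda$ and the conjugation action of $T$ preserve this volume and commute with each other. The map $Y_\theta\to S_\kappa$ is a principal $T/\{\pm1\}$-bundle.

\begin{defi}
A function has \emph{weight} $k\in\Z$ if conjugation by $\mathrm{diag}(t,t^{-1})$ multiplies it with $t^{2k}$. Write $f_k$ for the component of weight $k$ of a smooth function $f$. For a distribution $\mu$ put $\mu_k(f)=\mu(f_k)$, so that $\mu=\sum_k\mu_k$.

The matrix entries $b=A_{12}$ and $b'=B_{12}$ have weight $1$. For $k\geq0$ let $\mathcal P_k\subset C^\infty(Y_\theta)$ be the $R$-module generated by $b^k,b^{k-1}b',\ldots,b'^k$.
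\end{defi}

\begin{lem}
\label{lem:sections}
The space $\mathcal P_k$ is $\Lambda$-stable and dense in the space of smooth functions of weight $k$. Multiplication with $A_{21}^k$ is an isomorphism from $\mathcal P_k$ onto a twisted ideal $L$, under which $t_1^\star$ and $t_2^\star$ become $\tau$ and $\tau'_L$.
\end{lem}

\begin{proof}
The functions $b,b'$ have no common zero, since $A$ and $B$ do not commute. So every smooth function of weight $k$ is a combination of the $b^ib'^{k-i}$ with coefficients in $C^\infty(S_\kappa)$. Density follows, since $R$ is dense in $C^\infty(S_\kappa)$.

From $K_\theta^{-1}A=BAB^{-1}$ and $K_\theta B=ABA^{-1}$ we get $\tr K_\theta^{-1}A=x$ and $\tr K_\theta B=y$. This gives
\[ A_{11}=\frac{\lambda x}{1+\lambda},\quad A_{22}=\frac{x}{1+\lambda},\quad B_{11}=\frac{y}{1+\lambda},\quad B_{22}=\frac{\lambda y}{1+\lambda}. \]
So the upper right entries of $BA^{\pm1}$ and $AB^{\pm1}$ lie in $Rb+Rb'$, and $\mathcal P_k$ is $\Lambda$-stable. Applying $t_2^\star$ gives $(AB)_{22}=z/(1+\lambda)$. With $\kappa=(1+\lambda)^2/\lambda$ we find
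\[ A_{21}b=A_{11}A_{22}-1=\frac{x^2-\kappa}{\kappa},\qquad A_{21}b'=(AB)_{22}-A_{22}B_{22}=\frac{z}{1+\lambda}-\frac{xy}{\kappa}. \]
Hence multiplication with $A_{21}^k$ is injective, and its image $L$ is an ideal of $R$ containing $(x^2-\kappa)^k$. It commutes with $t_1^\star$, which fixes $A$. Define $\tau'_L$ by transporting $t_2^\star$.
\end{proof}

For $C\in G$ write $\widehat C=C-C^{-1}\in\mathfrak{su}(2)$. Let $D$ be the vector field on $Y_\theta$ with flow $(A,B)\mapsto(A,B\exp(s\widehat A))$. It commutes with $T$ and preserves the volume.

\begin{lem}
\label{lem:flow}
Let $\mu$ be a $\Lambda$-invariant distribution on $Y_\theta$ and $k\in\Z$. There is a finite set $\mathcal B\subset\R$ such that $D\mu_k=0$ on $\{x\notin\mathcal B\}$.
\end{lem}

\begin{proof}
By complex conjugation we may assume $k\geq0$. Identify $\mathcal P_k$ with $L$, so that $\mu$ restricts to an invariant functional $\ell$. Suppose $a>\sqrt\kappa$ and $(x-a)^Nf=(\tau-1)f'$ with $f,f'\in\mathcal P_k$. Then $f=(t_1^\star-1)(f'/(x-a)^N)$ is the coboundary of a smooth function, so $\ell(f)=0$. Hence $\ell$ is $\varepsilon$-regular for small $\varepsilon$. Let $\mathcal B$ be the set of numbers $\zeta+\zeta^{-1}$, where $\zeta$ is a root of unity at which $\ell$ is not regular. It is finite by Theorem \ref{thm:galois}.

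We have $Dx=0$, $Dy=2z-xy$ and $Dz=xz-2y$, so $D$ acts on $R$ as $(\xi-\xi^{-1})U\partial_U$. Moreover $DA=0$ and $Db'=t_1^\star b'-(t_1^{-1})^\star b'$. So $D$ preserves $\mathcal P_k$ and is compatible with the identification with $L$, and $\ct{Df}=0$ for all $f\in\mathcal P_k$. By Lemma \ref{lem:torsion} the class of $Df$ in $\overline L$ is killed by a product $h_1h_2\in\C[x]$, where the roots of $h_1$ lie in $\mathcal B$ and the roots of $h_2$ come from roots of unity at which $\ell$ is regular. For $\psi\in\C[x]$ the class of $\psi h_1Df$ is killed by $h_2$. Decomposing it into primary components gives
\[ \mu(\psi h_1Df)=0. \]
By continuity this holds for all smooth functions $\psi$ of $x$. So $\mu(\varphi(x)Df)=0$ for all smooth $\varphi$ that vanish near $\mathcal B$. By Lemma \ref{lem:sections} this extends to all smooth $f$ of weight $k$, which is the assertion.
\end{proof}

\begin{prop}
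\label{prop:bundle}
Let $\mu$ be a $\Lambda$-invariant distribution on $Y_\theta$ and $k\in\Z$. There is a finite $\Lambda$-invariant set $Z\subset S_\kappa$ such that over $S_\kappa\setminus Z$ the distribution $\mu_k$ is a constant multiple of the volume. If $k\neq0$, the constant is zero.
\end{prop}

\begin{proof}
We use $\tau,\tau',\rho$ also for the operators on $C^\infty(Y_\theta)$. Consider the volume preserving vector fields $D_y=\rho^{-1}D\rho$ and $D_z=\tau'D(\tau')^{-1}$. By Lemma \ref{lem:flow} and invariance, they kill $\mu_k$ on $\{y\notin\mathcal B\}$ and $\{z\notin\mathcal B\}$, respectively. From the formulas for $t_1$ and $t_2$ we get
\[ DA=0,\qquad DB=B\widehat A\neq0,\qquad D_yA=-A\widehat B,\qquad D_zA=-A\widehat{BA}. \]
As $B$ and $BA$ do not commute, $\widehat B$ and $\widehat{BA}$ are linearly independent. So $D,D_y,D_z$ span every tangent space of $Y_\theta$. Hence $\mu_k$ is locally a constant multiple of the volume on $\{x,y,z\notin\mathcal B\}$.

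Consider the set of points of $Y_\theta$ near which $\mu_k$ is not of this form. Let $Z$ be the Zariski closure of its image in $S_\kappa$. It is $\Lambda$-invariant and not all of $S_\kappa$, so it is finite by Lemma \ref{lem:algebraic}. The preimage of $S_\kappa\setminus Z$ is connected, so there is a single constant. The volume is $T$-invariant, so the constant vanishes for $k\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Composing with the average over $T$ identifies invariant distributions on $S_\kappa$ with invariant distributions $\mu=\mu_0$ on $Y_\theta$. They are determined by their restrictions to $R$. These are $\varepsilon$-regular for an $\varepsilon$ depending only on $\kappa$, as we saw in the proof of Lemma \ref{lem:flow}. So they form a finite-dimensional space by Corollary \ref{cor:finite}.

Apply Proposition \ref{prop:bundle} with $k=0$ to $\mu$ and to the area measure. After subtracting a multiple of the area we may assume that $\mu$ has finite support. Let $P$ be a point of the support and $m$ the order of $\mu$ at $P$. The leading term of $\mu$ at $P$ is a nonzero element of $\mathrm{Sym}^m(T_PS_\kappa\otimes\C)$ that is fixed by the stabilizer of $P$.

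Suppose $dx\neq0$ on $T_PS_\kappa$. Then $|x(P)|<\sqrt\kappa$. Near the ellipse through $P$ the twist $t_1$ has the form $(x,\phi)\mapsto(x,\phi+\arccos(x/2))$, for a suitable angle $\phi$. A nonzero power of $t_1$ fixes $P$, and its derivative is a nontrivial transvection with axis $\ker dx$. Conjugating by $\rho$ gives the same for $dy$ and $dz$. Two of these three differentials are independent at $P$, so the leading term is fixed by two transvections with different axes. The invariants in $\mathrm{Sym}^m$ of a transvection with axis $\C v$ are the multiples of $v^m$. Hence $m=0$, and $\mu$ is a combination of counting measures of finite orbits. The last assertion follows from Proposition \ref{prop:orbits}.
\end{proof}

\section{Higher genus and free groups}
\label{S:genus}

The proofs of Theorems \ref{thm:surface} and \ref{thm:free} have two steps. First, the case $k\neq0$ of Proposition \ref{prop:bundle} gives invariance under the twist flow along the boundary of a handle. Second, invariance under one twist flow propagates to all others.

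\subsection{The boundary of a handle}

Let $\mathcal Y\subset G^2$ be the union of the $Y_\theta$ for $0<\theta<\pi$. It is a manifold, and $\theta:\mathcal Y\to(0,\pi)$ is a proper submersion. Let $t_0:\mathcal Y\to\mathcal Y$ be the map that conjugates $(A,B)$ by $[A,B]$.

\begin{prop}
\label{prop:boundary}
Let $\mathcal Z\to(0,\pi)$ be a submersion, and let $\mu$ be a distribution on $\mathcal Y\times_{(0,\pi)}\mathcal Z$ that is invariant under $t_0,t_1,t_2$, acting on the first factor. On the open set $\{xyz\neq0,\ 2+2\cos\theta\notin\mathcal K\}$ it is invariant under $T$, acting on the first factor.
\end{prop}

\begin{proof}
Let $k\neq0$. Pullback by $t_0$ multiplies functions of weight $k$ with $e^{2ik\theta}$, so $(e^{2ik\theta}-1)\mu_k=0$. The zeros of $e^{2ik\theta}-1$ are simple. Hence $\mu_k$ is a finite sum of pushforwards of distributions $\nu$ on fibers $Y_\theta\times\mathcal Z_\theta$. For $\psi\in C_c^\infty(\mathcal Z_\theta)$ the distribution $f\mapsto\nu(f\otimes\psi)$ on $Y_\theta$ is $\Lambda$-invariant and equals its component of weight $k$. By Proposition \ref{prop:bundle} it is supported over finite orbits. So $\mu_k$ vanishes on the given open set, by Proposition \ref{prop:orbits}. Therefore $\mu=\mu_0$ there.
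\end{proof}

\subsection{Propagation}

Let a countable group $\Gamma$ act analytically on a connected real analytic manifold $M$. Suppose the action preserves a smooth positive volume and is ergodic. Let $\mu=u\cdot\vol$ be an invariant distribution, where $u$ is a generalized function.

\begin{defi}
For $P\in M$ let $\mathcal E_P\subset T_PM$ be the space of values $X(P)$ of smooth real vector fields with $Xu=0$ near $P$. Let $W$ be the set of points where $\dim\mathcal E_P$ is maximal. It is open and invariant, hence dense by ergodicity, and $\mathcal E$ is an invariant smooth subbundle of $TW$. An analytic vector field on $M$ is \emph{adapted} if its restriction to $W$ is a section of $\mathcal E$.
\end{defi}

The set of adapted vector fields is $\Gamma$-invariant. By continuity it is enough to check the condition on a dense subset of $W$.

\begin{lem}
\label{lem:span}
If the adapted vector fields span some tangent space of $M$, then $\mu$ is a constant multiple of $\vol$ on $W$.
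\end{lem}

\begin{proof}
They span on an open set, which meets $W$. So $\mathcal E=TW$, and $u$ is locally constant on $W$. By ergodicity it is constant there.
\end{proof}

\begin{defi}
A \emph{twist} $(t,f,X)$ consists of an element $t\in\Gamma$, an analytic function $f:M\to[-2,2]$ and an analytic vector field $X$ with the following property. On $\{|f|<2\}$ there is a smooth action $\Phi$ of $\R/2\pi\Z$ that preserves $f$, is generated by $X$ times a nowhere vanishing function of $f$, and satisfies
\[ t(P)=\Phi_{\alpha(P)}(P),\qquad\alpha=\arccos(f/2). \]
\end{defi}

\begin{lem}
\label{lem:shear}
Let $(t,f,X)$ be a twist. If there is an adapted vector field $X'$ with $X'f\not\equiv0$, then $X$ is adapted.
\end{lem}

\begin{proof}
The points $P\in W$ with $X'f(P)\neq0$ and $\alpha(P)/\pi\notin\Q$ are dense in $W$. Fix one, put $v=X'(P)$, and let $\Xi$ be the generator of $\Phi$. Then
\[ dt^n(v)=d\Phi_{n\alpha(P)}\big(v+n\,d\alpha(v)\,\Xi(P)\big)\in\mathcal E_{t^nP}. \]
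Let $n\to\infty$ along a sequence with $n\alpha(P)\to0$ in $\R/2\pi\Z$. Then $t^nP\to P$ and $n^{-1}dt^n(v)\to d\alpha(v)\Xi(P)$. As $\mathcal E$ is closed in $TW$ and $d\alpha(v)\neq0$, we get $X(P)\in\mathcal E_P$.
\end{proof}

\subsection{Surfaces}

We return to the setting of the introduction. For a simple closed curve $\gamma$ let $f_\gamma:M\to[-2,2]$ be its trace and $X_\gamma$ the Hamiltonian vector field of $f_\gamma$. We use the following known facts.
\begin{enumerate}
\item The manifold $M$ is connected and $\Gamma$ acts ergodically \cite{Gol97}.
\item The Dehn twist $t_\gamma$ gives a twist $(t_\gamma,f_\gamma,X_\gamma)$. If $\gamma$ is separating, then $\Phi$ conjugates the representation on one side of $\gamma$ by the centralizer of the holonomy of $\gamma$ \cite{Gol86}, \cite{Gol97}.
\item The $X_\gamma$ span the tangent space of $M$ at almost every point \cite{GX}.
\item Modulo boundary twists, which act trivially on $M$, the group $\Gamma$ is generated by Dehn twists along nonseparating curves. It acts transitively on these curves \cite[Theorem 4.11 and \S1.3]{FM}.
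\item If $\Sigma$ is closed of genus at least $2$, every representation with dense image has a dense orbit \cite{PX2}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $\delta$ be the boundary of a handle of $\Sigma$. In terms of the standard generators, a representation is a triple $(A,B,C)$ with $[A,B]=\omega(C)$. Here $(A,B)$ describes the handle, $C$ lies in the product $N$ of $G^{2g-2}$ and the boundary classes, and $\omega:N\to G$ is a word map. By the assumption on $\Sigma$ the function $\tr\omega$ is not constant. Hence neither is $f_\delta$.

The function $\tr\omega$ is algebraic, so it has finitely many critical values. Let $\mathcal Z$ be the set of $C\in N$ such that $\omega(C)=K_\theta$ for some $0<\theta<\pi$ with $2\cos\theta$ a regular value of $\tr\omega$. As $\omega$ is equivariant for conjugation, $\mathcal Z$ is a manifold and $\theta:\mathcal Z\to(0,\pi)$ is a submersion. The natural map $\mathcal Y\times_{(0,\pi)}\mathcal Z\to M$ is a principal circle bundle over the complement of finitely many level sets of $f_\delta$. The maps $t_0,t_1,t_2$ lift Dehn twists, and by (2) the action of $T$ on the first factor lifts the twist flow of $\delta$.

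We lift $\mu$ by averaging over the fibers and apply Proposition \ref{prop:boundary}. It gives $X_\delta u=0$ outside $\{xyz=0\}$ and finitely many level sets of $f_\delta$. These are proper analytic subsets of $M$, so $X_\delta$ is adapted.

Let $\gamma$ be any simple closed curve with $f_\gamma$ not constant. There is a nonseparating curve $\eta$ with $\{f_\gamma,f_\eta\}\not\equiv0$. Otherwise $f_\gamma$ would be invariant under each $t_\eta$ on the dense set $\{|f_\eta|<2\}$. It would then be $\Gamma$-invariant by (4), and constant by (1).

Apply this to $\gamma=\delta$. By Lemma \ref{lem:shear} the field $X_\eta$ is adapted for one nonseparating curve, hence for all of them by (4). Applying it to an arbitrary $\gamma$ and using Lemma \ref{lem:shear} again, we see that every $X_\gamma$ is adapted. By (3) and Lemma \ref{lem:span} we have $\mu=c\cdot\vol$ on $W$. This open invariant set is dense and contains every point with dense orbit. The last assertion follows from (5).
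\end{proof}

\subsection{Free groups}

\begin{proof}[Proof of Theorem \ref{thm:free}]
The action of $\Aut(F_n)$ on $G^n$ is ergodic for $n\geq3$ \cite{Gel}. Write $C_1,\ldots,C_n$ for the coordinates. Take $\mathcal Z=(0,\pi)\times G\times G^{n-2}$. The map
\[ \mathcal Y\times_{(0,\pi)}\mathcal Z\to G^n,\qquad(A,B,h,C_3,\ldots,C_n)\mapsto(hAh^{-1},hBh^{-1},C_3,\ldots,C_n) \]
is a principal $T$-bundle over a dense open set, and $t_0,t_1,t_2$ lift automorphisms of $F_n$. Let $X_0$ be the volume preserving vector field that conjugates $(C_1,C_2)$ infinitesimally by $\widehat K$, where $K=[C_1,C_2]$. By Proposition \ref{prop:boundary} it is adapted.

The function $X_0(\tr C_1C_3)$ is not identically zero. Since $C_1C_3$ and $C_3$ are related by an automorphism of $F_n$, there is an adapted field $X'$ with $X'(\tr C_3)\not\equiv0$. The Nielsen move $C_2\mapsto C_2C_3$ is a twist with function $\tr C_3$. Its vector field moves only $C_2$, with velocity $C_2\widehat{C}_3$. By Lemma \ref{lem:shear} this field is adapted. By invariance, for distinct $i,j,k$ and $C\in\{C_j,C_k,C_jC_k\}$ the field that moves only $C_i$, with velocity $C_i\widehat C$, is adapted. If $C_j$ and $C_k$ do not commute, the three elements $\widehat C$ span $\mathfrak{su}(2)$. Now apply Lemma \ref{lem:span}.
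\end{proof}

\section{Examples}

\begin{expl}
We write out a relation for $w=3$ and $L=R$. The cubic $P=y^3+3y^2z-z^3$ is $\tau$-invariant on the conic $x=-1$, and $(\tau-1)P=(x+1)Q$ with
\[ Q=(2+x-x^2)z^3+3(x-1)yz^2-3y^2z. \]
Let $\ell$ be invariant and $m_j=\ell(x^j)$. Using $xz=y+\tau z$, $yz=x+\tau'z$ and the equation of the surface one finds
\begin{gather*}
\ell(y^2z)=\ell(yz^2)=4m_1,\qquad\ell(xz^3)=8m_1,\\
\ell(xyz^2)=m_3+(8-\kappa)m_1,\qquad\ell(x^2z^3)=2m_3+(16-2\kappa)m_1.
\end{gather*}
So $\ell(Q)=3m_3-(8+\kappa)m_1$. For $\kappa<1$ the conic misses $S_\kappa$, and the third moment of an invariant distribution is determined by the first.
\end{expl}

\begin{expl}
For $\kappa=4$ no rotation number is missing, and Theorem \ref{thm:torus} fails. The space $S_4$ is the quotient of $\R^2/\Z^2$ by $\pm1$, with the linear action of $\mathrm{SL}_2(\Z)$. For every sequence $(a_d)_{d\geq0}$ of polynomial growth, the Fourier coefficients $a_{\gcd(m,n)}$ define an invariant distribution. If the sequence is unbounded, it is not a measure.
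\end{expl}

\begin{expl}
The exceptional set in Theorem \ref{thm:surface} cannot be omitted. On a closed surface of genus at least $2$ the representations onto binary dihedral groups form infinitely many finite orbits. So the invariant distributions supported on representations with non-dense image form an infinite-dimensional space.
\end{expl}

\end{document}
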